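\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\VMC}{\textsc{Vertex Multicut}}
\newcommand{\EMC}{\textsc{Edge Multicut}}
\newcommand{\defproblem}[4]{\begin{center}\fbox{\begin{minipage}{0.95\textwidth}#1\\
\begin{tabular}{l p{0.76\textwidth}}\textbf{Input}: & #2\\ \textbf{Parameter}: & #3\\ \textbf{Task}: & #4\end{tabular}
\end{minipage}}\end{center}}

\title{Multicut in (Nearly) Single-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph, a set of terminal pairs and an integer $k$, the \VMC{} problem asks for at most $k$ vertices whose removal disconnects every pair. \EMC{} asks the same for edges. For both problems the best known dependence on $k$ is $k^{O(k)}$. It is due to Chu, Liu, Lokshtanov, Peng, Tian and Xiao [2026], who asked whether \EMC{} has a single-exponential algorithm, and whether their $k^{O(k)}$ bound for shadow removal can be improved.

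We answer both questions positively. We give deterministic algorithms with running time $2^{O(k\log\log k)}n^{O(1)}$ for \VMC{} and $2^{O(k)}n^{O(1)}$ for \EMC. The second bound is optimal under the Exponential Time Hypothesis. The algorithms rest on two new tools. One is a shadow removal step for vertex cuts in undirected graphs with overhead $2^{O(k\log\log k)}$. The other is a single-exponential reduction from the shadowless case to \textsc{Almost 2-SAT}.
\end{abstract}

\section{Introduction}

A minimum cut between two vertices of a graph can be found in polynomial time. The picture changes when several pairs have to be separated at once. In \textsc{Multiway Cut}, all vertices of a terminal set must be separated from each other. In the more general \textsc{Multicut} problem, the pairs to be separated are arbitrary. We study \textsc{Multicut} in undirected graphs, with the size of the cut as the parameter.

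\defproblem{\VMC{} (VMC)}
{A graph $G=(V,E)$, a set $\mathbf T$ of pairs of vertices, and an integer $k$.}
{$k$.}
{Find $X\subseteq V$ with $|X|\le k$ such that no component of $G-X$ contains both vertices of a pair of $\mathbf T$, or report that there is no such set.}

In \EMC, the set $X$ consists of edges. We prove the following two results.

\begin{theorem}[Main]\label{thm:main}
\VMC{} can be solved deterministically in time $2^{O(k\log\log k)}n^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:edge}
\EMC{} can be solved deterministically in time $2^{O(k)}n^{O(1)}$. For every fixed $c$, the same bound holds for \VMC{} on graphs with no induced $K_{1,c}$ and on graphs with no $K_c$ minor.
\end{theorem}

Both theorems improve on the $2^{O(k\log k)}n^{O(1)}$ time algorithm of Chu et al.~\cite{Chu}. Theorem~\ref{thm:edge} settles the question about \EMC{} raised at the end of their paper. We do not obtain $2^{O(k)}n^{O(1)}$ for \VMC{} on all graphs; Section~\ref{sec:conclusion} points to the one step in which the factor $\log\log k$ is lost.

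\paragraph{Background and Complexity.}
\EMC{} reduces to \VMC{} with the same $k$, and both are NP-hard already for three pairs~\cite{DJP}. On stars, \EMC{} is \textsc{Vertex Cover}~\cite{GVY}. So under the Exponential Time Hypothesis (ETH)~\cite{IPZ}, neither problem has a $2^{o(k)}n^{O(1)}$ time algorithm. The exponent we obtain for \EMC{} is therefore optimal up to a constant factor.

\paragraph{Parameterized Algorithms for Cut and Separation Problems.}
Marx~\cite{Marx} introduced important separators and used them to show that \textsc{Multiway Cut} is fixed-parameter tractable. Chen, Liu and Lu~\cite{CLL} gave a single-exponential algorithm, and Cygan et al.~\cite{CPPW} reached $O^*(2^k)$, where $O^*$ hides polynomial factors. For \textsc{Multicut}, fixed-parameter tractability was proved independently by Marx and Razgon~\cite{MR} and by Bousquet, Daligault and Thomass\'e~\cite{BDT}.

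The algorithm of Marx and Razgon takes time $O^*(2^{O(k^3)})$. It starts from a known multicut $W$ and has three superexponential steps. It guesses how the solution partitions $W$, it performs \emph{shadow removal}, and it reduces to \emph{bipedal} instances. Chitnis et al.~\cite{CCHM} lowered the cost of shadow removal to $2^{O(k^2)}$. Chu et al.~\cite{Chu} redesigned the last two steps, after which each of the three costs $k^{O(k)}$.

\paragraph{Methods and Corollaries.}
We keep the overall plan of Marx and Razgon and replace all three steps. The partition of $W$ and the bipedal reduction together cost $2^{O(k)}$, even for vertex cuts. Shadow removal costs $2^{O(k\log\log k)}$ in general, and $2^{O(k)}$ in the cases of Theorem~\ref{thm:edge}. Correlation clustering on general unweighted graphs reduces to \EMC{} with the same cost~\cite{DEFI}, so it can now be solved in time $O^*(2^{O(k)})$ as well, where $k$ is the number of disagreements.

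\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Problem & New Bound & Previous Bound & Remark\\
\midrule
\VMC & $O^*(2^{O(k\log\log k)})$ & $O^*(2^{O(k\log k)})$~\cite{Chu} & Main\\
\EMC & $O^*(2^{O(k)})$ & $O^*(2^{O(k\log k)})$~\cite{Chu} & Tight under ETH\\
Undirected shadow removal & $O^*(2^{O(k\log\log k)})$ & $O^*(2^{O(k\log k)})$~\cite{Chu} & Theorem~\ref{thm:cover}\\
\bottomrule
\end{tabular}
\caption{Summary of the results.}
\end{table}

\paragraph{Related Work.}
Lokshtanov et al.~\cite{LMR} showed that time $O^*(2^{O(k)})$ suffices for a $2$-approximation. Weighted \textsc{Multicut} is fixed-parameter tractable by flow augmentation~\cite{KMP}. Anand et al.~\cite{ALLS} recently improved the dependence on the input size $N$, solving \EMC{} in randomized time $f(k)N^{1+o(1)}$; we make no attempt to optimize the polynomial factor. Dabrowski et al.~\cite{DJO} extend shadow covering for edge cuts to a setting that includes group-labelled graphs.

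\subsection{Proof Outline}

By iterative compression we know a multicut $W$ of size at most $k+1$. The \emph{shadow} of a solution $X$ consists of the vertices of $G-X$ that cannot reach $W$. We first remove the shadow. We then give each vertex a list of two labels, one of which names its component in $G-X$. What remains is an instance of \textsc{Almost 2-SAT}.

\paragraph{Shadow Covering.}
We need a set that contains the shadow and avoids $X$. For a suitable $X$, the neighborhood of each shadow component is an important separator. Selecting an important separator of size $s$ costs $O(s)$ guessed bits. For edge cuts these neighborhoods are disjoint, so $O(k)$ bits suffice in total; Lokshtanov and Marx~\cite{LM} used this idea for clustering problems. For vertex cuts the neighborhoods may overlap heavily, and we cannot pay for all of them.

We therefore delete the vertices of $X$ as soon as they have been paid for. We work in $O(\log k)$ phases, each of which halves an upper bound $s$ on the size of the neighborhoods. A phase first encloses the components with large neighborhoods in regions that contain at most $s$ vertices of $X$. It then deletes one largest neighborhood in each part so obtained. Our guesses also delete many vertices outside $X$, and these could destroy the importance of the remaining separators. To prevent that, it is enough to spare $2k$ particular vertices. A phase that deletes $d$ vertices of $X$ then costs about $d\log(2+k/d)$ bits, and these costs sum to $O(k\log\log k)$.

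\paragraph{Bipedal Lists.}
Suppose first that the partition of $W$ is known. Around each class we grow a farthest minimum cut, asking for one boundary vertex at a time whether it lies in the class. If the cuts grow by $\Delta$ in total, then the part of the graph covered by three or more of them has only $O(\Delta)$ neighbors outside $X$. We label these neighbors and continue inside that part only. The total number of questions is linear in $\sigma=\sum_C|N(C)|$, where $C$ ranges over the classes.

If the classes are the components of $G-X$, then $\sigma$ may be of order $k^2$. So we first run the procedure on three classes, obtained by coloring the components at random. This costs $O(k)$ bits and reveals every vertex of $X$ that sees all three colors. Once these vertices are deleted we have $\sigma\le 3k$. Now the partition of $W$ can be found with $O(k)$ bits, and a second run yields the lists.

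\paragraph{Paper Organization.}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:framework} derives Theorems~\ref{thm:main} and~\ref{thm:edge} from the two main steps, which are proved in Sections~\ref{sec:shadow} and~\ref{sec:lists}. Section~\ref{sec:conclusion} discusses what remains open.

\section{Preliminary}\label{sec:prelim}

\subsection{Basics}

Graphs are undirected unless stated otherwise, $n$ is the number of vertices, and components are identified with their vertex sets. For a vertex set $D$, we write $N(D)$ for the set of vertices outside $D$ with a neighbor in $D$, and $N[D]=D\cup N(D)$. The function $D\mapsto|N(D)|$ is submodular. Logarithms are binary. In asymptotic bounds, $\log\log k$ stands for $\log\log(k+4)$.

A set $X$ is a \emph{multicut} of $(G,\mathbf T)$ if no component of $G-X$ contains both vertices of a pair. Pairs $(v,v)$ are allowed; they force $v\in X$. For disjoint sets $W$ and $X$, the \emph{shadow} of $X$ with respect to $W$ is the union of the components of $G-X$ that avoid $W$. We call $X$ \emph{shadowless} if it is disjoint from $W$ and its shadow is empty.

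\subsection{Separators}

A $v$--$z$ separator is a set $S$ of vertices other than $v$ and $z$ that meets every $v$--$z$ path. Let $D_S$ be the component of $v$ in $G-S$. A minimal separator $S$ is \emph{important} if no separator $S'$ has $|S'|\le|S|$ and $D_{S'}\supsetneq D_S$. There are at most $4^s$ important $v$--$z$ separators of size at most $s$, and they can be listed in time $4^sn^{O(1)}$~\cite{CLL}, \cite[Chapter~8]{Book}. We use this in the following form.

\begin{definition}[Regions]
Let $U\subseteq V(G)$. A \emph{region} of $(G,U)$ is a nonempty set $D\subseteq U$ with $G[D]$ connected. Its \emph{order} is $|N_G(D)|$. It is \emph{important} if every region that properly contains it has larger order.
\end{definition}

Every region lies in an important region of no larger order.

\begin{lemma}\label{lem:imp}
Each vertex lies in at most $4^s$ important regions of order at most $s$. All these regions can be listed in time $2^{O(s)}n^{O(1)}$.
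\end{lemma}

\begin{proof}
Add a vertex $z$ adjacent to all of $V(G)\setminus U$, and let $v\in U$. For every $v$--$z$ separator $S$, the set $D_S$ is a region of order at most $|S|$. Hence, if $D\ni v$ is an important region, then $S=N(D)$ is an important separator with $D_S=D$. To list the important regions, compute $D_S$ for all $v$ and all important $S$ of size at most $s$. Then discard every set that lies properly inside another one of no larger order.
\end{proof}

For $A\subseteq F\subseteq V(G)$, let $\lambda(A,F)=\min\{|N(D)| : A\subseteq D\subseteq F\}$. By submodularity, the sets attaining the minimum are closed under union. Let $D(A,F)$ be the largest of them. The value $\lambda(A,F)$ is the size of a minimum vertex cut between $A$ and a new vertex adjacent to $V(G)\setminus F$. The set $D(A,F)$ consists of the $v\in F$ with $\lambda(A+v,F)=\lambda(A,F)$. So both can be computed in polynomial time.

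\begin{lemma}\label{lem:far}
Let $D=D(A,F)$ and $v\in F\setminus D$. Then $D(A,F-v)=D$, $\lambda(A+v,F)>\lambda(A,F)$, and $D(A+v,F)\supseteq D$.
\end{lemma}

\begin{proof}
The first two claims follow from the definition of $D$. Let $D'=D(A+v,F)$. Since $|N(D\cap D')|\ge|N(D)|$, submodularity gives $|N(D\cup D')|\le|N(D')|$. Hence $D\subseteq D'$.
\end{proof}

We also use Menger's theorem for digraphs, together with the following consequence of its proof by augmenting paths. If there are $\ell+1$ disjoint $S$--$T$ paths, then for any $\ell$ disjoint $S$--$T$ paths there are $\ell+1$ disjoint $S$--$T$ paths whose ends in $T$ include the ends of the given ones.

\subsection{Guessing}

We describe branching in terms of advice. Some objects, such as a solution, are \emph{hidden} from the algorithm. An output can be \emph{guessed with $b$ bits} if a deterministic algorithm produces it from the known data and a suitable advice string of length at most $b$. The advice may depend on the hidden objects. On correct advice, each of our procedures runs in time $2^{O(k)}n^{O(1)}$. We try all strings and abort the runs that exceed this time or reach an undefined step. This gives a family of at most $2^b$ outputs that contains a correct one, in time $2^{b+O(k)}n^{O(1)}$.

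Define
\[
\psi(a,b)=a\log(2+b/a),\qquad \psi(0,b)=0 .
\]
This function is nondecreasing in both arguments and concave in $a$. Moreover $\psi(a,b)\ge a$, and $\psi(ca,cb)=c\,\psi(a,b)$ for $c>0$.

The next lemma constructs a cover-free family; see~\cite{BG} for nearly optimal constructions. We include a short proof, which uses the hash functions of~\cite{FKS} and a halving argument as in~\cite{SS}.

\begin{lemma}[Selection]\label{lem:select}
Let $\Omega$ be a known set of size $\nu\ge1$. Let $A,B\subseteq\Omega$ be hidden disjoint sets with $|A|\le a$ and $|B|\le b$. A set $S$ with $A\subseteq S\subseteq\Omega\setminus B$ can be guessed in time $\nu^{O(1)}$ with
$O\big(\psi(a,b)+\log(a+2)\log\log(4\nu)\big)$ bits.
\end{lemma}

\begin{proof}
We may take $a=|A|$ and $b=|B|$. If one of them is zero, output $\emptyset$ or $\Omega$. Otherwise the advice starts with $a$ and $b$. Identify $\Omega$ with $\{1,\dots,\nu\}$. The product of $|x-y|$ over $x\in A$ and $y\in B$ has at most $ab\log\nu$ prime divisors. The advice names a prime $p$ that does not divide it, with $\log p=O(\log(a+b)+\log\log(4\nu))$.

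For $1\le\alpha<p$, let $h_\alpha(x)=(\alpha x\bmod p)\bmod 4b$. Fix $x\in A$ and $y\in B$. If $h_\alpha(x)=h_\alpha(y)$, then $(\alpha x\bmod p)-(\alpha y\bmod p)$ is a nonzero multiple of $4b$ of absolute value at most $p-1$, and this multiple determines $\alpha$. So at most a $1/(2b)$ fraction of all $\alpha$ make $x$ and $y$ collide. It follows that for every $A'\subseteq A$, some $h_\alpha$ maps at least half of $A'$ outside $h_\alpha(B)$.

Start with $S=\emptyset$. In round $j=0,1,\dots$, apply this to $A'=A\setminus S$, which has size at most $a2^{-j}$. The advice names $\alpha$ and the set $I=h_\alpha(A')\setminus h_\alpha(B)$, and we add $h_\alpha^{-1}(I)$ to $S$. After at most $1+\log a$ rounds we have $A\subseteq S$. Since $\log\binom{4b}{i}=O(\psi(i,b))$, round $j$ costs $O(\log p+\psi(a2^{-j},b))$ bits. The bound follows from
\[
\sum_{j\ge0}\psi(a2^{-j},b)\le\sum_{j\ge0} a2^{-j}\big(j+\log(2+b/a)\big)=O(\psi(a,b))
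\]
and $(1+\log a)\log(a+b)=O(\psi(a,b))$.
\end{proof}

\section{Framework}\label{sec:framework}

The algorithm has four parts: iterative compression, shadow removal, finding bipedal lists, and solving the instance with the help of the lists. The first and the last are essentially those of Marx and Razgon~\cite{MR}.

\paragraph{Part I: Iterative compression.}
Our compression problem does not require the solution to separate the vertices of $W$. So no partition of $W$ is guessed at this point.

\defproblem{\textsc{Vertex Multicut Compression} (VMC-Compression)}
{An instance $(G,\mathbf T,k)$ of VMC and a multicut $W$ with $|W|\le k+1$.}
{$k$.}
{Find a \emph{solution}, that is, a multicut of size at most $k$, or report that there is none.}

\begin{theorem}\label{thm:compress}
An instance of VMC can be solved in polynomial time with at most $n$ calls to VMC-Compression, each with parameter $k$ and on an induced subgraph of $G$.
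\end{theorem}

\begin{proof}
Insert the vertices one at a time, each time keeping the pairs with both vertices present. A solution for the previous graph, together with the new vertex, is a multicut $W$ of size at most $k+1$ for the current graph. If some intermediate instance has no solution, then neither has the input.
\end{proof}

\paragraph{Part II: Shadow removal.}
The following theorem is proved in Section~\ref{sec:shadow}.

\begin{theorem}\label{thm:shadowless}
Given an instance $I$ of VMC-Compression, one can compute in time $2^{O(k\log\log k)}n^{O(1)}$ a family of instances, each with at most $n$ vertices and parameter at most $k$, such that
\begin{itemize}
\item a solution of any of them yields a solution of $I$ in polynomial time;
\item if $I$ has a solution, then one of them has a shadowless solution.
\end{itemize}
If $c$ is fixed and $G$ has no induced $K_{1,c}$ or no $K_c$ minor, then time $2^{O(k)}n^{O(1)}$ suffices.
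\end{theorem}

\paragraph{Part III: Finding bipedal lists.}
In a bipedal instance in the sense of~\cite{MR}, each component of $G-W$ has at most two neighbors in $W$. This is useful because it leaves each vertex only two choices. We aim for the latter property directly.

\begin{definition}[Bipedal Lists]
A \emph{bipedal list assignment} gives each vertex $v$ a set $L(v)$ of at most two labels. It \emph{fits} $X$ if the components of $G-X$ can be given pairwise distinct labels so that every $v\notin X$ has the label of its component in $L(v)$.
\end{definition}

\begin{theorem}\label{thm:lists}
Given $G$, $k$ and $W$ with $|W|\le k+1$, one can compute $2^{O(k)}$ bipedal list assignments in time $2^{O(k)}n^{O(1)}$ such that, for every shadowless set $X$ with $|X|\le k$, one of them fits $X$.
\end{theorem}

This theorem is proved in Section~\ref{sec:lists}.

\paragraph{Part IV: Solving instances with bipedal lists.}
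Deleting a variable from a 2-CNF formula removes all clauses in which it occurs. In time $O^*(2^{O(k)})$ one can find at most $k$ variables whose deletion makes a given formula satisfiable, or decide that there are none. This is the variable-deletion form of \textsc{Almost 2-SAT}~\cite{RO,CPPW,MR}.

\begin{theorem}\label{thm:solve}
Given $(G,\mathbf T,k)$ and a bipedal list assignment that fits some multicut of size at most $k$, one can find a multicut of size at most $k$ in time $2^{O(k)}n^{O(1)}$.
\end{theorem}

\begin{proof}
Pad every list to size two, and let one Boolean variable per vertex choose its label. For each edge, forbid every choice of different labels for its ends. For each pair of $\mathbf T$, forbid every choice of equal labels. Each forbidden choice is a clause with at most two literals. Deleting a multicut that the lists fit leaves a satisfiable formula. Conversely, suppose that deleting $X$ leaves a satisfiable formula. Then the labels are constant on each component of $G-X$ and differ on each remaining pair, so $X$ is a multicut.
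\end{proof}

\paragraph{Putting the parts together.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:compress} it is enough to solve VMC-Compression. Apply Theorem~\ref{thm:shadowless}, then Theorem~\ref{thm:lists} to each instance produced, and then Theorem~\ref{thm:solve} to each list assignment. If the input has a solution, one of these runs finds a multicut, which yields a solution of the input. Every candidate can be checked in polynomial time. The total time is $2^{O(k\log\log k)}\cdot2^{O(k)}\cdot2^{O(k)}\cdot n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Both graph classes are closed under induced subgraphs. So the same proof, with the last sentence of Theorem~\ref{thm:shadowless}, gives the claims about \VMC.

Given an instance of \EMC, attach $k+1$ pendant edges to every vertex and take the line graph, which has no induced $K_{1,3}$. For each $(s,t)\in\mathbf T$, pair every pendant edge at $s$ with every pendant edge at $t$. An edge multicut of the input is a vertex multicut of the new instance. Conversely, a vertex multicut of size at most $k$ misses a pendant edge at every vertex. Hence its non-pendant elements form an edge multicut of the input.
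\end{proof}

\section{Shadow Removal}\label{sec:shadow}

We first prove a covering theorem that does not refer to terminal pairs. We then apply it to VMC-Compression.

\subsection{Shadow Covering}

The next definition is a form of the closest sets of~\cite{MR}.

\begin{definition}[Closest Set]
Let $Y\subseteq V\setminus W$ have shadow $R$. We call $Y$ \emph{closest} to $W$ if every $D\subseteq V\setminus W$ that meets $Y$ satisfies
\[
|N(D)\setminus(Y\cup R)|>|D\cap Y| .
\]
\end{definition}

Throughout this subsection $G$, $W$ and $k\ge1$ are known. A closest set $Y$ with $|Y|\le k$ and its shadow $R$ are hidden. A \emph{cover} is a set $Z$ with $R\subseteq Z\subseteq V\setminus(W\cup Y)$.

\begin{theorem}\label{thm:cover}
A cover can be guessed with $O(k\log\log k+\log n)$ bits.
\end{theorem}

\begin{theorem}\label{thm:light}
Let $\beta$ be the total size of the distinct sets $N(K)$, where $K$ ranges over the components of $G[R]$. A cover can be guessed with $O(k+\beta+\log n)$ bits.
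\end{theorem}

Each proof uses Lemma~\ref{lem:select} only $O(\log 2k)$ times, always with $a=O(k)$ and $\nu\le2^{O(k)}n$. One use thus costs $O(\psi(a,b)+\eta)$ bits, where $\eta=\log(2k)\log(2k+\log n)$. By the inequality $xy\le x^2+y^2$, the terms $\eta$ add up to
\begin{equation}\label{eq:eta}
O\big(\log^4(2k)+\log^2(2k+\log n)\big)=O(k+\log n).
\end{equation}

\begin{definition}[State]
A \emph{state} is a pair $(G',U)$, where $G'$ is an induced subgraph of $G$ and $U\subseteq V(G')\setminus W$, such that
\begin{enumerate}[(S1)]
\item every vertex of $Y\cup R$ that is present in $G'$ lies in $U$;
\item every $D\subseteq U$ that meets $Y$ satisfies $|N_{G'}(D)\setminus(Y\cup R)|>|D\cap Y|$.
\end{enumerate}
The \emph{pieces} of the state are the components of $G'[R\cap U]$.
\end{definition}

The algorithm knows the current state, but not its pieces. The initial state is $(G,V\setminus W)$. Neighborhoods, regions and orders refer to the state under discussion. Since $N_G(R)\subseteq Y$, condition (S1) gives $N(K)\subseteq Y\cap U$ for every piece $K$.

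\begin{lemma}\label{lem:state}
The following hold in every state.
\begin{enumerate}[(a)]
\item Every piece is an important region.
\item A region of order at most $s$ contains at most $s$ vertices of $Y$.
\item If a region $D$ avoids $Y$ and $N(D)$ meets $R$, then $D$ is a proper subset of a piece.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A region $D$ that properly contains a piece $K$ meets $N(K)\subseteq Y$. The set $N(D)$ contains the disjoint sets $N(K)\setminus D$ and $N(D)\setminus(Y\cup R)$. By (S2), $|N(D)|>|N(K)\setminus D|+|D\cap Y|\ge|N(K)|$.

(b) This is immediate from (S2).

(c) The region $D$ contains a vertex of $N_G[R]\subseteq R\cup Y$, and hence a vertex of $R$. It is connected and avoids $Y$, so it lies in a piece $K$. Since $N(K)$ avoids $R$, we have $D\ne K$.
\end{proof}

The next lemma removes an arbitrary known set from $U$. We call this \emph{settling} the set.

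\begin{lemma}[Settling]\label{lem:settle}
Let $(G',U)$ be a state, let $H\subseteq U$ be known, and let $a=|H\cap(Y\cup R)|$. With $O(\psi(a,k)+\eta)$ bits one can guess $Q\subseteq H$ such that $(G'-Q,\,U\setminus H)$ is a state.
\end{lemma}

\begin{proof}
Put $U'=U\setminus H$, $Y'=Y\cap U'$, $V_0=V(G')\setminus(Y\cup R)$ and $T=V_0\setminus U'$. Build a digraph $\Gamma$ on $V_0$ together with two copies $y^1,y^2$ of each $y\in Y'$. Each vertex of $V_0\cap U'$ has arcs to its neighbors in $V_0$, and both copies of $y$ have arcs to the neighbors of $y$ in $V_0$. No arc leaves a vertex of $T$. Let $S=\{y^1:y\in Y'\}$.

We claim that for each $y\in Y'$ there are $|Y'|+1$ disjoint paths from $S+y^2$ to $T$. Otherwise, by Menger's theorem, a set $C$ of size at most $|Y'|$ meets all such paths. Let $q\ge1$ be the number of vertices of $S+y^2$ outside $C$. Then $|C\cap V_0|\le q-1$. Let $D$ be the set of vertices reachable from these $q$ vertices in $\Gamma-C$, with each copy replaced by its original. Then $D\subseteq U'$, $|D\cap Y|\ge\max\{1,q-1\}$, and $N(D)\cap V_0\subseteq C$. This contradicts (S2).

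Fix $|Y'|$ disjoint paths from $S$ to $T$, and let $B_0$ be the set of their ends in $T$. By augmentation, for each $y\in Y'$ there is a family $\mathcal P_y$ of $|Y'|+1$ disjoint paths from $S+y^2$ to $B_0+b_y$, for some $b_y\in T$. Let $B=B_0\cup\{b_y:y\in Y'\}$. Then $|B|\le2k$, and $B$ avoids $Y\cup R$. By Lemma~\ref{lem:select}, guess a set $Q\subseteq H$ that contains $H\cap(Y\cup R)$ and avoids $B$.

Condition (S1) holds for the new pair by the choice of $Q$. For (S2), let $D\subseteq U'$ and $y\in D\cap Y$. Exactly $|D\cap Y|+1$ paths of $\mathcal P_y$ start at copies of vertices of $D$. On each of them, take the first vertex of $V_0\setminus D$. These vertices are distinct neighbors of $D$ outside $Y\cup R$. They lie in $U'\cup B$, so none of them is in $Q$.
\end{proof}

We can now describe one phase.

\begin{lemma}[Halving]\label{lem:phase}
Let $1\le s\le2k$ be an integer, and let $(G',U)$ be a state whose pieces have order at most $s$. One can guess a state $(G'',U'')$ with $U''\subseteq U$ whose pieces have order at most $s/2$. Moreover, with $d=|Y\cap(U\setminus U'')|$, the guess uses $O(\psi(d,k)+\eta)$ bits, and $|R\cap(U\setminus U'')|\le4d$.
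\end{lemma}

\begin{proof}
\emph{Step 1: enclosing the large pieces.}
Let $\mathcal M$ consist of the inclusion-wise maximal sets among the regions of order at most $s$. These regions are important, so Lemma~\ref{lem:imp} lets us compute $\mathcal M$, and at most $k4^s$ of its members meet $Y$. Every piece lies in a member of $\mathcal M$.

Define hidden regions $M_1,\dots,M_r\in\mathcal M$ greedily. Given $M_1,\dots,M_{j-1}$, let $O_j=\bigcup_{i<j}N[M_i]$. If some component $K_j$ of $G'[(R\cap U)\setminus O_j]$ has more than $s/2$ neighbors outside $O_j$, choose $M_j\in\mathcal M$ with $K_j\subseteq M_j$. Otherwise stop, with $r=j-1$. Put
\[
I_j=M_j\setminus O_j,\qquad S_j=N(M_j)\setminus O_j,\qquad Y_j=N(K_j)\setminus O_j,\qquad S=\bigcup_jS_j .
\]
The sets $I_i$ and $S_i$ with $i<j$ partition $O_j$. We have $K_j\subseteq I_j$, $Y_j\subseteq Y\cap U\cap(I_j\cup S_j)$ and $|Y_j|>s/2$. Moreover,
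\begin{equation}\label{eq:enclose}
N(I_j)\subseteq S .
\end{equation}
Indeed, a neighbor of $I_j$ lies in $O_{j+1}$. It cannot lie in $I_i$ with $i<j$, because $I_j$ avoids $N[M_i]$.

Use Lemma~\ref{lem:select} twice to guess
\begin{enumerate}[(i)]
\item a family $\mathcal A\subseteq\mathcal M$ that contains $M_1,\dots,M_r$ and no other region meeting $Y$;
\item a vertex set $J$ that contains $S$ and no other vertex of $\bigcup_jN(M_j)$.
\end{enumerate}
Let $H_1=U\cap J\cap\bigcup_{M\in\mathcal A}N(M)$. Then $S\cap U\subseteq H_1$. A region $M\in\mathcal A$ other than $M_1,\dots,M_r$ avoids $Y$, and by maximality it is not a proper subset of a piece. So $N(M)$ avoids $R$, by Lemma~\ref{lem:state}(c). By the choice of $J$, it follows that
\begin{equation}\label{eq:H1}
H_1\cap R\subseteq S .
\end{equation}
Settle $H_1$, and call the new state $(G_1,U_1)$.

Each new piece lies in an old piece, and its neighbors are neighbors of that piece. So its order is at most $s$. Since $S$ avoids $U_1$, it follows from~\eqref{eq:enclose} that each component of $G_1[U_1]$ lies in one of the sets $I_j$ or avoids $O_{r+1}$. In a component of the second kind every piece has order at most $s/2$, because the greedy process has stopped.

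\medskip
\emph{Step 2: deleting largest neighborhoods.}
We now work in $(G_1,U_1)$. Call a component $C$ of $G_1[U_1]$ \emph{heavy} if it contains a piece of order greater than $s/4$. For heavy $C$, let $K_C$ be a piece in $C$ of maximum order, and let $t_C$ be that order. Let $h$ be the number of heavy components. Use Lemma~\ref{lem:select} twice more to guess
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item a set $\mathcal T$ of pairs $(C,t)$, where $C$ is a component of $G_1[U_1]$ and $1\le t\le s$, that contains $(C,t_C)$ for every heavy $C$ and no other pair in which $C$ meets $Y$;
\item a family $\mathcal B\subseteq\mathcal D$ that contains every $K_C$ and no region meeting $Y$.
\end{enumerate}
Here $\mathcal D$ is the family of important regions $D$ such that $(C,|N(D)|)\in\mathcal T$ for the component $C\supseteq D$. It contains every $K_C$ by Lemma~\ref{lem:state}(a).

Let $H_2=U_1\cap\bigcup_{D\in\mathcal B}N(D)$. We claim that $H_2$ avoids $R$. Otherwise, by Lemma~\ref{lem:state}(c), some $D\in\mathcal B$ is a proper subset of a piece $K$. Since $D$ is important, $|N(K)|>|N(D)|$. In particular $N(K)\neq\emptyset$, so the component $C$ that contains $K$ meets $Y$. By the choice of $\mathcal T$, this component is heavy and $|N(D)|=t_C\ge|N(K)|$, a contradiction.

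Settle $H_2$, and call the new state $(G'',U'')$. It has the same pieces as $(G_1,U_1)$. From each heavy component $C$, at least the $t_C$ vertices of $N(K_C)\subseteq Y$ have been deleted. Suppose that a piece had order greater than $s/2$ after Step~1. Then it lies in a heavy component $C\subseteq I_j\subseteq M_j$ with $t_C>s/2$. Lemma~\ref{lem:state}(b), applied to $M_j$ in $(G',U)$, gives $|C\cap Y|\le s$. So the piece now has order at most $s-t_C<s/2$.

\medskip
\emph{The cost.}
Each heavy component loses more than $s/4$ vertices of $Y$, so $hs\le4d$. We claim that also $rs\le4d$. Fix $j$. By~\eqref{eq:H1}, $K_j$ avoids $H_1$, so it lies in a piece of $(G_1,U_1)$. If $|Y_j\cap H_1|<s/4$, this piece has order greater than $s/4$, and then $I_j$ contains a heavy component. In either case, at least $s/4$ vertices of $Y\cap(I_j\cup S_j)$ lie in $U\setminus U''$. The sets $I_j\cup S_j$ are disjoint, which proves the claim. In particular $|R\cap(U\setminus U'')|\le|S|\le rs\le4d$.

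Selections (i), (iii) and (iv) have $a\le4d/s$ and $b\le k4^s$, and for these values
\[
\psi(a,k4^s)\le2sa+\psi(a,k)\le8d+\psi(4d,k).
\]
Selection (ii) has $a,b\le4d$. The two settled sets contain at most $5d$ vertices of $Y\cup R$. So each of the six guesses costs $O(\psi(d,k)+\eta)$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
The pieces of the initial state have order at most $k$. Let $m=\lceil\log k\rceil+1$, and apply Lemma~\ref{lem:phase} for $s=2^{m-1},\dots,2,1$. The resulting values $d_1,\dots,d_m$ sum to at most $k$. By concavity,
\begin{equation}\label{eq:entropy}
\sum_{i=1}^m\psi(d_i,k)\le m\,\psi(k/m,k)=k\log(m+2)=O(k\log\log k).
\end{equation}

In the final state $(G',U)$ all pieces have order zero. Let $Z_1$ be the union of the regions of order zero. Then $R\cap U\subseteq Z_1$, and $Z_1$ avoids $Y$ by Lemma~\ref{lem:state}(b). Furthermore, $|R\setminus U|\le4k$. By Lemma~\ref{lem:select}, with $O(k+\eta)$ bits we guess a set $Z_2\subseteq V\setminus W$ that contains $R\setminus U$ and avoids $Y$. Then $Z_1\cup Z_2$ is a cover. The number of bits is as claimed by~\eqref{eq:eta} and~\eqref{eq:entropy}.
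\end{proof}

When $\beta$ is small, no deletions are needed. The following proof is a deterministic version of the independent sampling of important separators in~\cite{LM,MR}.

\begin{proof}[Proof of Theorem~\ref{thm:light}]
We stay in the initial state. For each power of two $s$ with $1\le s<2k$, let $\Omega_s$ be the family of neighborhoods of important regions with order in $(s/2,s]$. Let $A_s\subseteq\Omega_s$ consist of the neighborhoods of pieces, and let $B_s\subseteq\Omega_s$ consist of the neighborhoods of important regions that meet $Y$. Members of $A_s$ are subsets of $Y$, and by (S2) members of $B_s$ are not. So we can select a subfamily of $\Omega_s$ that contains $A_s$ and avoids $B_s$. Let $Z$ be the union of all important regions whose neighborhood is empty or selected. By Lemma~\ref{lem:state}(a) and~(b), $Z$ is a cover.

We have $|B_s|\le k4^s$, and for $a\geq1$,
\[
\psi(a,k4^s)\le a\log\big(8^s(1+k2^{-s}/a)\big)\le3sa+2k2^{-s}.
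\]
Since $\sum_ss|A_s|\le2\beta$, the bound follows from~\eqref{eq:eta}.
\end{proof}

\begin{lemma}\label{lem:beta}
Fix $c$. If $G$ has no induced $K_{1,c}$ or no $K_c$ minor, then $\beta=O(k)$.
\end{lemma}

\begin{proof}
In the first case, each vertex of $Y$ is adjacent to fewer than $c$ components of $G[R]$.

The second case is a standard sparsity argument. By Mader's theorem~\cite{Mader}, every minor of $G$ with $\ell$ vertices has $O(\ell)$ edges. It is therefore $O(1)$-degenerate and has $O(\ell)$ cliques. Keep one component $K$ for each distinct nonempty neighborhood. Start from the edgeless graph on $Y$ and go through these components. Whenever $N(K)$ is not yet a clique, add one missing edge inside it. The result is a minor of $G$, so it has $O(k)$ edges and $O(k)$ cliques. Hence $O(k)$ components were kept. Contract each of them to a vertex and keep only these vertices and $Y$. This gives a minor with $O(k)$ vertices and at least $\beta$ edges.
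\end{proof}

\subsection{Applying Shadow Covering to VMC-Compression}

The pushing argument and the torso operation below are due to Marx and Razgon~\cite{MR}. We give the proofs because our compression problem differs slightly from theirs.

\begin{lemma}\label{lem:push}
If an instance $(G,\mathbf T,W,k)$ has a solution, then it has a solution $X$ such that $X\setminus W$ is closest to $W\setminus X$ in $G-(X\cap W)$.
\end{lemma}

\begin{proof}
Let $V_X$ be the union of the components of $G-X$ that meet $W$. Choose a solution $X$ that minimizes $|V_X|$ and, subject to that, $|X|$. If the claim fails, then some $D\subseteq V\setminus W$ meets $X$ and has $|N(D)\cap V_X|\le|D\cap X|$. Let $X'=(X\setminus D)\cup(N(D)\cap V_X)$, so that $|X'|\le|X|$.

The set $V_X\setminus N[D]$ contains $W\setminus X'$, and its neighborhood lies in $X'$. Hence $V_{X'}\subseteq V_X\setminus N[D]$. So every component of $G-X'$ avoids $X$ or avoids $W$. Both $X$ and $W$ are multicuts, and therefore so is $X'$. If $N(D)$ meets $V_X$, then $|V_{X'}|<|V_X|$. Otherwise $|V_{X'}|\le|V_X|$ and $|X'|<|X|$. Both cases contradict the choice of $X$.
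\end{proof}

Let $Z\subseteq V\setminus W$. The \emph{torso} $G_Z$ has vertex set $V\setminus Z$. Two vertices are adjacent in it if $G$ has a path between them whose internal vertices all lie in $Z$. Put $\phi(v)=\{v\}$ for $v\notin Z$, and $\phi(v)=N(C)$ if $v$ lies in the component $C$ of $G[Z]$. Let $\mathbf T_Z$ be the union of the sets $\phi(s)\times\phi(t)$ over $(s,t)\in\mathbf T$.

\begin{lemma}\label{lem:torso}
Let $W$ be a multicut of $(G,\mathbf T)$, and let $X\subseteq V\setminus Z$. Then $X$ is a multicut of $(G,\mathbf T)$ if and only if it is a multicut of $(G_Z,\mathbf T_Z)$. If $X$ avoids $W$ and its shadow lies in $Z$, then $X$ is shadowless in $G_Z$.
\end{lemma}

\begin{proof}
Two vertices outside $Z$ are connected in $G-X$ exactly when they are connected in $G_Z-X$. This gives the last claim. It also shows that a path from $\phi(s)$ to $\phi(t)$ in $G_Z-X$ yields an $s$--$t$ path in $G-X$. Conversely, take an $s$--$t$ path in $G-X$ with $(s,t)\in\mathbf T$. It meets $W$, so it has a vertex outside $Z$. Its first and last such vertices form a pair of $\mathbf T_Z$ that is connected in $G_Z-X$.
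\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shadowless}]
Try every $X_W\subseteq W$ of size at most $k$. Delete $X_W$ and the pairs that meet it, and lower the budget by $|X_W|$. Run the procedure of Theorem~\ref{thm:cover} on $G-X_W$ and $W\setminus X_W$ with all advice strings. For each resulting set $Z\subseteq V\setminus W$, output the torso instance.

By Lemma~\ref{lem:torso}, $W\setminus X_W$ is a multicut of this instance, and any solution of it together with $X_W$ solves the input. If the input has a solution, take $X$ from Lemma~\ref{lem:push} and $X_W=X\cap W$. Then one of the sets $Z$ is a cover for $Y=X\setminus W$, and $Y$ is a shadowless solution of the corresponding instance. For the two graph classes, use Theorem~\ref{thm:light} and Lemma~\ref{lem:beta} in place of Theorem~\ref{thm:cover}.
\end{proof}

\section{Finding Bipedal Lists}\label{sec:lists}

In this section $G$ and $W$ are known, and a shadowless set $X$ is hidden. The main work is in the following lemma, which is proved in Section~\ref{sec:core}.

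\begin{lemma}\label{lem:core}
Let $C_1,\dots,C_r$ be a hidden partition of $V\setminus X$ into classes, each a (possibly empty) union of components of $G-X$. Suppose that the sets $W\cap C_i$ are known, and let $\sigma=\sum_i|N(C_i)|$. With $7\sigma$ bits one can guess in polynomial time sets $F_i\supseteq C_i$ such that every vertex $v$ satisfies
\begin{enumerate}[(a)]
\item $v$ lies in at most two of the sets $F_i$;
\item if $v\in N(C_i)$ for at least three indices $i$, then $v$ lies in none of the sets $F_i$.
\end{enumerate}
\end{lemma}

\subsection{Finding the Partition of $W$}

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
We show that lists that fit $X$ can be guessed with $O(k)$ bits.

\medskip
\emph{Step 1: shrinking the neighborhoods.}
For $x\in X$, let $d_x$ be the number of components of $G-X$ adjacent to $x$. Color the components independently and uniformly with three colors. The probability that $x$ misses a color is at most $3(2/3)^{d_x}$. We have $3d(2/3)^d\le3$ for every integer $d\ge0$. So there is a coloring in which the sum of $d_x$ over the vertices $x$ that miss a color is at most $3k$. Fix such a coloring, and guess the colors of the vertices of $W$ with $2|W|$ bits.

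Apply Lemma~\ref{lem:core} to the three color classes, for which $\sigma\le3k$. Let $X_0$ be the set of vertices that lie in none of $F_1,F_2,F_3$. Then $X_0\subseteq X$, and $X_0$ contains every vertex that sees all three colors. In $G^*=G-X_0$, the set $X\setminus X_0$ is shadowless and leaves the same components $C$ as before. These now satisfy
\[
\sum_C|N_{G^*}(C)|\le3k .
\]

\emph{Step 2: partitioning $W$.}
Obtain $G^+$ from $G^*$ by attaching a new pendant vertex to each vertex of $W$. A component $C$ is a region of $(G^+,V(G^*))$ of order $t_C=|N_{G^*}(C)|+|C\cap W|$. Take a vertex $w\in W$ that has not been assigned yet, and let $C$ be its component. Guess $t_C$ in unary. By Lemma~\ref{lem:imp}, another $2t_C$ bits name an important region $D\supseteq C$ of order at most $t_C$. Because of the pendant vertices, $|D\cap W|\le t_C$. So $t_C$ further bits determine $C\cap W$. Repeating this finds the partition of $W$ with $O(\sum_Ct_C)=O(k)$ bits.

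\medskip
\emph{Step 3: the lists.}
Apply Lemma~\ref{lem:core} to $G^*$, now with the components as the classes. Again $\sigma\le3k$. Put $L(v)=\{i:v\in F_i\}$ for $v\in V(G^*)$, and $L(v)=\emptyset$ for $v\in X_0$. This is a bipedal list assignment that fits $X$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:core}}\label{sec:core}

We maintain sets $A_i$ and $F_i$, and a set $U$ of \emph{unresolved} vertices. The sets $A_i$ only grow, while the sets $F_i$ and $U$ only shrink. Write $A=\bigcup_iA_i$. The algorithm works in rounds. At the start of each round the following hold.
\begin{enumerate}[({I}1)]
\item $W\cap C_i\subseteq A_i\subseteq C_i\subseteq F_i$ for all $i$, and $U\cap A=\emptyset$.
\item $F_i\cap N[A_j]=\emptyset$ whenever $i\ne j$.
\item Every vertex of $N(U)$ lies in $A$ or in none of the sets $F_i$.
\item Every vertex outside $U$ satisfies (a) and (b).
\end{enumerate}
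Initially $A_i=W\cap C_i$, $F_i=V\setminus N[A\setminus A_i]$ and $U=V\setminus W$. The invariants hold because there are no edges between different classes.

\paragraph{One round.}
\begin{enumerate}
\item For each $i$ do the following, where $D_i$ always denotes the current set $D(A_i,F_i)$. While there is a vertex $v\in N(D_i)\cap U\cap F_i$, ask whether $v\in C_i$. If so, add $v$ to $A_i$. If not, remove $v$ from $F_i$.

The sets $D_i$ are then kept fixed for the rest of the round. Let $a(v)$ be the number of indices $i$ with $v\in D_i$, and let $b(v)$ be the number with $v\in N(D_i)$. Put
\[
S=\{v\in U: a(v)\le2\text{ and }a(v)+b(v)\ge3\}.
\]
\item Remove $U\setminus D_i$ from each $F_i$. For each $v\in S$ with $a(v)\ge1$, use two bits to ask which class $C_i$ with $v\in D_i$ contains $v$, if any. If $v\in C_i$, add $v$ to $A_i$. If there is no such class, remove $v$ from all sets $F_i$.
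\item Remove $N[A\setminus A_i]$ from each $F_i$. Let $U'=\{v\in U:a(v)\ge3\}\setminus A$.
\end{enumerate}
Let $A_i^0$, $F_i^0$ and $A^0$ denote the sets at the start of the round, and put
\[
\Delta_i=|N(D_i)|-\lambda(A^0_i,F^0_i),\qquad\Delta=\sum_i\Delta_i .
\]
If $\Delta>0$, start a new round with $U'$ in place of $U$. If $\Delta=0$, remove $U'$ from all sets $F_i$ and stop.

Step~1 is the usual branching on a farthest minimum cut~\cite{CLL}, restricted to $U$. By Lemma~\ref{lem:far}, $D_i$ only grows during this step, and there are at most $\Delta_i$ positive answers for the index $i$.

\begin{lemma}\label{lem:invariants}
We have $C_i\cap N[U]\subseteq D_i$ for all $i$. After Step~3, the invariants hold with $U'$ in place of $U$.
\end{lemma}

\begin{proof}
Step~1 preserves $A_i\subseteq C_i\subseteq F_i$. By (I1) and (I3), $C_i\cap N(U)\subseteq A^0_i\subseteq D_i$. Let $v\in C_i\cap U$. Since $X$ is shadowless, there is a path inside $C_i$ from $v$ to $W$. Follow it up to its first vertex outside $U$, which lies in $D_i$. If $v\notin D_i$, this part of the path contains a vertex of $N(D_i)\cap U\cap C_i$, and Step~1 would not have ended. This proves the first claim.

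So Steps~2 and~3 remove no vertex of $C_i$ from $F_i$, and (I1) is preserved. Step~3 ensures (I2). Note that after the round, every vertex of $S$ lies in $A$ or in none of the sets $F_i$.

For (I3), let $v\in N(U')$. If $v\notin U$, then $v\in N(U)$ and the old invariant applies. If $v\in U$, then $a(v)+b(v)\ge3$, because $v$ has a neighbor in three of the sets $D_i$. As $v\notin U'$, it follows that $v\in A$ or $v\in S$.

For (I4), let $v\in U\setminus U'$. If $v\in A$, then (a) follows from (I2), and (b) holds because $v\notin X$. Otherwise $a(v)\le2$, which gives (a). Suppose that $v\in N(C_i)$ for three indices $i$. By the first claim, $v\in N[D_i]$ for each of them, so $v\in S$. As $v\notin A$, it lies in none of the sets $F_i$.
\end{proof}

The next lemma compares each $D_i$ with its private part. Chu et al.~\cite{Chu} use such a comparison for minimum isolating cuts that cover the whole graph. We need a version with an error term.

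\begin{lemma}\label{lem:triple}
At most $\Delta$ vertices $v\in S$ have $a(v)\ge1$.
\end{lemma}

\begin{proof}
Let $P_i=D_i\setminus\bigcup_{j\ne i}N[D_j]$. By (I2) we have $A^0_i\subseteq P_i\subseteq F^0_i$, and so $|N(P_i)|\ge|N(D_i)|-\Delta_i$. Let $p(v)$ be the number of indices $i$ with $v\in N(P_i)$. Summing over $i$ gives
\[
\sum_{v\in V}\big(b(v)-p(v)\big)\le\Delta .
\]
If $v\in N(P_i)$, then $v\in N[D_i]$, and $v\notin D_j$ for all $j\ne i$. There are three cases.
\begin{itemize}
\item If $a(v)=0$, then $p(v)\le b(v)$.
\item If $a(v)=1$, say $v\in D_i$, then only $i$ can contribute to $p(v)$. It does so only if $v\notin P_i$, which requires $b(v)\ge1$. So $p(v)\le\min\{1,b(v)\}$.
\item If $a(v)\ge2$, then $p(v)=0$.
\end{itemize}
Thus all terms of the sum are nonnegative. A vertex $v\in S$ with $a(v)=1$ has $b(v)\ge2$, and one with $a(v)=2$ has $b(v)\ge1$. Each of these contributes at least $1$.
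\end{proof}

\begin{lemma}\label{lem:boundary}
No vertex of $A^0$ has a neighbor in $U'$, and $|N(U')\setminus X|\le2\Delta$.
\end{lemma}

\begin{proof}
By (I2), every $v\in N[A^0]$ has $a(v)\le1$. This gives the first claim. By (I1) and (I3) for $U'$, it follows that $N(U')\setminus X\subseteq A\setminus A^0$. Step~1 adds at most $\Delta$ vertices to $A$, and so does Step~2, by Lemma~\ref{lem:triple}.
\end{proof}

It remains to count the negative answers. We charge them to the part of $X$ that becomes resolved in the round.

\begin{lemma}\label{lem:negative}
The number of negative answers in Step~1 is at most $3\Delta+\sum_i|N(C_i)\cap(U\setminus U')|$.
\end{lemma}

\begin{proof}
A vertex with a negative answer for $i$ leaves $F_i$, and $D_i$ only grows afterwards. So this vertex ends up in $N(D_i)\cap U$. To bound the size of that set, compare $D_i$ with
\[
E_i=(D_i\setminus U)\cup\big((C_i\cap U)\setminus N[U']\big).
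\]
By (I1) and Lemma~\ref{lem:invariants}, $A^0_i\subseteq E_i\subseteq D_i\subseteq F^0_i$. Hence $|N(D_i)|\le|N(E_i)|+\Delta_i$. The sets $E_i\subseteq D_i$ agree outside $U$, so $N(E_i)\setminus U\subseteq N(D_i)\setminus U$. Therefore
\[
|N(D_i)\cap U|\le|N(E_i)\cap U|+\Delta_i .
\]
Let $v\in N(E_i)\cap U$, and let $u\in E_i$ be a neighbor of $v$. We claim that $u\in C_i$ and that $u$ has no neighbor in $U'$. For $u\in U$ this is the definition of $E_i$. Otherwise $u\in N(U)\cap F_i^0$, so $u\in A^0_i$ by (I2) and (I3), and Lemma~\ref{lem:boundary} applies.

Thus $v\in N[C_i]\setminus U'$. If $v\in C_i$, then $v\notin E_i$ forces $v\in N(U')$. It follows that
\[
|N(E_i)\cap U|\le|N(C_i)\cap(U\setminus U')|+|C_i\cap N(U')| .
\]
Now sum over $i$ and apply Lemma~\ref{lem:boundary}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
The value $\lambda(A_i,F_i)$ never decreases, it grows by $\Delta_i$ in Step~1, and by (I1) it never exceeds $|N(C_i)|$. So the values of $\Delta$ over all rounds sum to at most $\sigma$, and there are at most $\sigma+1$ rounds. Each takes polynomial time.

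In the last round $\Delta=0$, so $N(U')\subseteq X$ by Lemma~\ref{lem:boundary}. The set $U'$ avoids $W$ and $X$ is shadowless, so $U'\subseteq X$. Removing $U'$ from all sets $F_i$ therefore keeps $C_i\subseteq F_i$. Together with (I4), this gives (a) and (b) for every vertex.

By Lemmas~\ref{lem:triple} and~\ref{lem:negative}, a round uses at most
\[
\Delta+\Big(3\Delta+\sum_i|N(C_i)\cap(U\setminus U')|\Big)+2\Delta
\]
bits. The sets $U\setminus U'$ of different rounds are disjoint. The total is therefore at most $6\sigma+\sigma=7\sigma$.
\end{proof}

\section{Conclusion and Discussion}\label{sec:conclusion}

We have shown that \EMC{} can be solved in time $2^{O(k)}n^{O(1)}$, which is optimal under ETH, and \VMC{} in time $2^{O(k\log\log k)}n^{O(1)}$.

It remains open whether \VMC{} has a single-exponential algorithm on all graphs. By Theorems~\ref{thm:lists} and~\ref{thm:solve}, it would be enough to prove Theorem~\ref{thm:cover} with $O(k+\log n)$ bits. Our loss occurs in~\eqref{eq:entropy}. Lemma~\ref{lem:settle} may have to spare $2k$ new vertices in each of the $O(\log k)$ phases, even if the phase deletes only $k/\log k$ vertices of the solution.

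Our shadow covering also relies on the graph being undirected, notably in Lemma~\ref{lem:state}(c). We do not know whether the $k^{O(k)}$ bound of Chu et al.~\cite{Chu} can be improved for directed graphs.

\begin{thebibliography}{99}

\bibitem{ALLS} A.~Anand, E.~Lee, Y.~Long, and T.~Saranurak. Local important separators with applications to unbreakable decomposition and multicut. arXiv:2610.39030, 2026.

\bibitem{BDT} N.~Bousquet, J.~Daligault, and S.~Thomass\'e. Multicut is FPT. \emph{SIAM J. Comput.}, 47(1):166--207, 2018.

\bibitem{BG} N.~H. Bshouty and A.~Gabizon. Almost optimal cover-free families. In \emph{CIAC}, 2017.

\bibitem{CLL} J.~Chen, Y.~Liu, and S.~Lu. An improved parameterized algorithm for the minimum node multiway cut problem. \emph{Algorithmica}, 55(1):1--13, 2009.

\bibitem{CCHM} R.~Chitnis, M.~Cygan, M.~Hajiaghayi, and D.~Marx. Directed subset feedback vertex set is fixed-parameter tractable. \emph{ACM Trans. Algorithms}, 11(4):28:1--28:28, 2015.

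\bibitem{Chu} H.~Chu, Y.~Liu, D.~Lokshtanov, J.~Peng, K.~Tian, and M.~Xiao. Faster parameterized vertex multicut. arXiv:2602.13981, 2026.

\bibitem{Book} M.~Cygan, F.~V. Fomin, \L.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh. \emph{Parameterized Algorithms}. Springer, 2015.

\bibitem{CPPW} M.~Cygan, M.~Pilipczuk, M.~Pilipczuk, and J.~O. Wojtaszczyk. On multiway cut parameterized above lower bounds. \emph{ACM Trans. Comput. Theory}, 5(1):3:1--3:11, 2013.

\bibitem{DJO} K.~K. Dabrowski, P.~Jonsson, S.~Ordyniak, G.~Osipov, and M.~Wahlstr\"om. Optimal FPT-approximability for modular linear equations. arXiv:2604.10369, 2026.

\bibitem{DJP} E.~Dahlhaus, D.~S. Johnson, C.~H. Papadimitriou, P.~D. Seymour, and M.~Yannakakis. The complexity of multiterminal cuts. \emph{SIAM J. Comput.}, 23(4):864--894, 1994.

\bibitem{DEFI} E.~D. Demaine, D.~Emanuel, A.~Fiat, and N.~Immorlica. Correlation clustering in general weighted graphs. \emph{Theor. Comput. Sci.}, 361(2--3):172--187, 2006.

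\bibitem{FKS} M.~L. Fredman, J.~Koml\'os, and E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. \emph{J. ACM}, 31(3):538--544, 1984.

\bibitem{GVY} N.~Garg, V.~V. Vazirani, and M.~Yannakakis. Primal-dual approximation algorithms for integral flow and multicut in trees. \emph{Algorithmica}, 18(1):3--20, 1997.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.}, 63(4):512--530, 2001.

\bibitem{KMP} E.~J. Kim, T.~Masa\v{r}\'{\i}k, M.~Pilipczuk, R.~Sharma, and M.~Wahlstr\"om. On weighted graph separation problems and flow augmentation. \emph{SIAM J. Discrete Math.}, 38(1):170--189, 2024.

\bibitem{LM} D.~Lokshtanov and D.~Marx. Clustering with local restrictions. \emph{Inf. Comput.}, 222:278--292, 2013.

\bibitem{LMR} D.~Lokshtanov, P.~Misra, M.~S. Ramanujan, S.~Saurabh, and M.~Zehavi. FPT-approximation for FPT problems. In \emph{SODA}, pages 199--218, 2021.

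\bibitem{Mader} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.}, 174:265--268, 1967.

\bibitem{Marx} D.~Marx. Parameterized graph separation problems. \emph{Theor. Comput. Sci.}, 351(3):394--406, 2006.

\bibitem{MR} D.~Marx and I.~Razgon. Fixed-parameter tractability of multicut parameterized by the size of the cutset. \emph{SIAM J. Comput.}, 43(2):355--388, 2014.

\bibitem{RO} I.~Razgon and B.~O'Sullivan. Almost 2-SAT is fixed-parameter tractable. \emph{J. Comput. Syst. Sci.}, 75(8):435--450, 2009.

\bibitem{SS} J.~P. Schmidt and A.~Siegel. The spatial complexity of oblivious $k$-probe hash functions. \emph{SIAM J. Comput.}, 19(5):775--786, 1990.

\end{thebibliography}
\end{document}
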